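\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\Hit}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\MCG}{\mathcal{MCG}^{\pm}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\fa}{\mathfrak a}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\eps}{\epsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}

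\title{Rigidity of Hitchin components with the Thurston metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Royden's theorem in higher rank. Equip the $\PSL_d(\R)$ Hitchin component of a closed surface with the Thurston metric defined by the spectral radius, the Hilbert length, or any other linear functional that is strictly positive on the closed Weyl chamber. Then the isometry group is generated by the extended mapping class group and the contragredient involution. The metric determines the genus and $d$, and it determines the functional up to scale and duality. For dominant functionals, the only non-surjective isometric embeddings between Hitchin components of a given surface are the Fuchsian embeddings of Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Throughout, $S$ is a closed oriented surface of genus $g\ge2$ with fundamental group $\Gamma$, Teichm\"uller space $\T(S)$ and extended mapping class group $\MCG(S)$.

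Royden \cite{Royden} proved that all isometries of the Teichm\"uller metric come from $\MCG(S)$. Ivanov \cite{Ivanov} found a second proof through the curve complex, and Benirschke--Serv\'an \cite{BS} went on to classify isometric embeddings. For Thurston's asymmetric metric \cite{Thurston}, the isometry group was determined by Walsh \cite{Walsh}. Local and infinitesimal versions were obtained by Dumas--Lenzhen--Rafi--Tao \cite{DLRT} for the punctured torus, and in general by Pan \cite{Pan} and Huang--Ohshika--Papadopoulos \cite{HOP}.

The higher rank counterpart of $\T(S)$ is the \emph{Hitchin component} $\Hit_d(S)$. Composing Fuchsian representations with the irreducible representation $\PSL_2(\R)\to\PSL_d(\R)$ embeds $\T(S)$ in $\mathrm{Hom}(\Gamma,\PSL_d(\R))/\mathrm{PGL}_d(\R)$. We identify $\T(S)$ with its image, the \emph{Fuchsian locus}, and $\Hit_d(S)$ is the component containing it. It is a cell of dimension $(2g-2)(d^2-1)$ \cite{Hitchin}, and $\Hit_2(S)=\T(S)$. Besides mapping classes, it carries the \emph{contragredient involution} $\rho^*(\gamma)=\rho(\gamma^{-1})^T$.

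One expects these to be the only isometries of the natural metrics on $\Hit_d(S)$. For the pressure metric of \cite{BCLS} this is a conjecture, recorded by Bridgeman--Canary--Labourie \cite{BCL}. As evidence, they determined for $g\ge3$ the diffeomorphisms that preserve the intersection function on $\Hit_3(S)$ and on the self-dual loci. We are not aware of an earlier determination of the isometry group for any of the standard metrics on $\Hit_d(S)$ with $d\ge3$. Here we determine it for the Thurston metric, for all $d$ and $g$.

\subsection{The Thurston metric in higher rank}
Let $\fa_d=\{v\in\R^d:\sum v_i=0\}$. The simple roots and fundamental weights are $\alpha_k(v)=v_k-v_{k+1}$ and $\omega_k(v)=v_1+\dots+v_k$, for $1\le k<d$. For $A\in\PSL_d(\R)$, let $\lambda(A)\in\fa_d$ list the logarithms of the moduli of the eigenvalues in decreasing order.

We call $\varphi\in\fa_d^*$ \emph{positive} if it is a combination of all the $\alpha_k$ with strictly positive coefficients. Equivalently, $\varphi>0$ on the nonzero vectors of the closed chamber $v_1\ge\dots\ge v_d$. We call $\varphi\neq0$ \emph{dominant} if it is a nonnegative combination of the $\omega_k$. Dominant functionals are positive. The main examples are the logarithmic spectral radius $v_1$ and the Hilbert length $v_1-v_d$. Put $\varphi^*(v)=\varphi(-v_d,\dots,-v_1)$.

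For positive $\varphi$, define the entropy and the normalized length by
\[
h(\rho)=\limsup_{T\to\infty}\frac1T\log\#\{[\gamma]:\varphi(\lambda(\rho(\gamma)))\le T\},\qquad
L_\rho(\gamma)=h(\rho)\,\varphi(\lambda(\rho(\gamma))),
\]
where $[\gamma]$ runs over conjugacy classes. Following Carvajales--Dai--Pozzetti--Wienhard \cite{CDPW}, the \emph{Thurston metric} is
\[
\mathrm d_\varphi(\rho,\sigma)=\log D(\rho,\sigma),\qquad D(\rho,\sigma)=\sup_{\gamma\ne1}\frac{L_\sigma(\gamma)}{L_\rho(\gamma)} .
\]
On the Fuchsian locus $L$ is the hyperbolic length, and $\mathrm d_\varphi$ is Thurston's original metric. Mapping classes are isometries. So is the contragredient involution, because $L_{\rho^*}(\gamma)=L_\rho(\gamma^{-1})$. The metric is unchanged if $\varphi$ is replaced by $\varphi^*$ or by a positive multiple.

\begin{theorem}[\cite{CDPW}, Sections 6 and 7]\label{thm:CDPW}
We have $\mathrm d_\varphi(\rho,\sigma)\ge0$, with equality if and only if $L_\rho=L_\sigma$. This happens exactly when $\sigma=\rho$, or when $\varphi=\varphi^*$ and $\sigma=\rho^*$.
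\end{theorem}

Let $\Hit_d^\varphi(S)$ be the resulting asymmetric metric space. As a set it is $\Hit_d(S)$ if $\varphi\ne\varphi^*$, and the quotient of $\Hit_d(S)$ by the contragredient involution otherwise. The results of Walsh and Pan suggest the following.

\begin{question}\label{question}
What is the isometry group of $\Hit_d^\varphi(S)$? Does the metric determine $S$, $d$, $\varphi$ and the Fuchsian locus?
\end{question}

\subsection{Main results}
Our answers come from a single theorem. It assumes neither smoothness nor surjectivity, and the map need only be defined near the Fuchsian locus.

\begin{theorem}\label{thm:main}
Let $S$ and $S'$ be closed oriented surfaces of genera $g\ge g'\ge2$. Let $d,d'\ge2$, and let $\varphi\in\fa_d^*$ and $\varphi'\in\fa_{d'}^*$ be positive. Assume that $d'\le d$ or that $\varphi'$ is dominant. Let $U\subset\Hit_d(S)$ be a connected open set containing $\T(S)$, and let
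\[
F:(U,\mathrm d_\varphi)\longrightarrow\Hit_{d'}^{\varphi'}(S')
\]
preserve distances. Then there is a homeomorphism $f:S\to S'$ such that the following hold.
\begin{enumerate}[(a)]
\item If $d=2$, then $F(X)$ is the Fuchsian point $f_*X$ for every $X\in\T(S)$.
\item If $d\ge3$, then $d'=d$, the functional $\varphi'$ is a positive multiple of $\varphi$ or of $\varphi^*$, and $F$ is the restriction of $\rho\mapsto f_*\rho$ or of $\rho\mapsto f_*\rho^*$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Global rigidity]\label{thm:global}
Let $d\ge3$ and let $\varphi$ be positive. Every distance-preserving self-map of $\Hit_d^\varphi(S)$ is surjective, and
\[
\Isom(\Hit_d^\varphi(S))=\begin{cases}\MCG(S)\times\Z_2,&\text{if }\varphi\ne\varphi^*,\\ \MCG(S),&\text{if }\varphi=\varphi^*,\end{cases}
\]
where $\Z_2$ is generated by the contragredient involution.
\end{theorem}

\begin{theorem}[Rigidity of genus, rank and functional]\label{thm:top}
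Let $\varphi$ and $\varphi'$ be positive. Then $\Hit_d^\varphi(S)$ and $\Hit_{d'}^{\varphi'}(S')$ are isometric if and only if $g'=g$, $d'=d$, and $\varphi'$ is a positive multiple of $\varphi$ or of $\varphi^*$.
\end{theorem}

\begin{theorem}[Rigidity of embeddings]\label{thm:embed}
Let $\varphi$ be positive and let $\varphi'$ be dominant. The Fuchsian locus is the only subset of $\Hit_{d'}^{\varphi'}(S)$ isometric to $\T(S)$. If $d\ge3$ and $d'\ne d$, then $\Hit_d^\varphi(S)$ does not embed isometrically in $\Hit_{d'}^{\varphi'}(S)$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item For $d=d'=2$ and $S=S'$, Theorem \ref{thm:main} is contained in \cite{Walsh,Pan,HOP}.
\item The assumption $g'\le g$ is needed, since finite coverings induce isometric embeddings.
\item For $d\ge3$ a single simple root is not positive in our sense, so the simple root metrics of \cite{CDPW} are not covered. Nor do we treat isometries of arbitrary open sets or of single tangent spaces, as \cite{Pan,HOP} do for $d=2$.
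\item For horofunctions of the analogous metric on filling currents, see \cite{JMG}.
\end{itemize}
\end{remark}

\subsection{Idea of proof}
The proofs for $\T(S)$ rest on the fact that maximal stretch is attained on a measured lamination. This is not available in higher rank, and we detect simple curves through the \emph{asymmetry} of the metric instead. Pinching a simple curve of a hyperbolic surface to length $\eps$ costs about $\log\log(1/\eps)$, while coming back costs $\log(1/\eps)$. In Section \ref{sec:short} we prove a converse in $\Hit_d(S)$: along any sequence with this behaviour, the distance back is governed by a fixed simple multicurve. As in \cite{Ivanov,Walsh}, this produces a map of curve complexes and hence a homeomorphism. It also relates the lengths of each simple curve at $\rho$ and at $F(\rho)$, up to unknown constants and orientations.

In Section \ref{sec:twist} we remove these ambiguities by expanding the eigenvalues of Dehn twisted curves in exponential series. The exponents recover the root system. Such expansions were used in \cite{BCL} to prove simple length rigidity, and that theorem finishes our argument when $g\ge3$. Genus two is treated directly. Wang \cite{Wang} recently proved simple Hilbert length rigidity for $g\ge3$. His proof also uses rationally independent spectra, linear maps matching them along curves that meet once, and positivity of minors by deformation to the Fuchsian locus. We do not use his theorem.

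\section{Preliminaries}

Primes denote objects attached to the target of $F$. By choosing representatives, we always regard $F$ as a distance-preserving map into $\Hit_{d'}(S')$. All simple closed curves are essential.

\subsection{Length functions}
Fix a hyperbolic structure $X=\Gamma\backslash\HH$ on $S$, and write $|\gamma|=L_X(\gamma)$. Let $\mathcal M$ be the cone of finite measures on $T^1X$ invariant under the geodesic flow, with the weak-$*$ topology. An oriented closed geodesic $\gamma$ is an element of $\mathcal M$ of mass $|\gamma|$.

\begin{theorem}\label{thm:facts}
Let $\rho\in\Hit_d(S)$.
\begin{enumerate}[(a)]
\item \textup{(\cite{Labourie})} For $\gamma\neq1$, $\rho(\gamma)$ has a lift to $\mathrm{SL}_d(\R)$ with distinct positive eigenvalues. There is $C=C(\rho)$ with $C^{-1}|\gamma|\le\alpha_k(\lambda(\rho(\gamma)))\le C|\gamma|$ for all $\gamma$ and $k$.
\item \textup{(\cite{Sambarino,BCLS}, see also \cite[Section 5]{CDPW})} $L_\rho$ extends to a linear function on $\mathcal M$, and $L_\rho(\mu)$ is continuous in $(\rho,\mu)$.
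\item \textup{(\cite{MZ,BCLS2})} There is a $\Gamma$-invariant Radon measure $\nu_\rho$ on the space of geodesics of $\HH$ whose intersection number with each $\gamma$ is $\lambda_1(\rho(\gamma))-\lambda_d(\rho(\gamma))$.
\end{enumerate}
\end{theorem}

By (b), $D$ is finite and continuous. Hence, if $F$ preserves distances, then $\rho\mapsto L'_{F(\rho)}(\gamma)$ is continuous for every $\gamma$. When we treat $\rho(\gamma)$ as a matrix, we mean the lift in (a). These lifts multiply correctly up to sign.

Call $u\in\fa_d$ \emph{generic} if $\alpha_1(u),\dots,\alpha_{d-1}(u)$ are linearly independent over $\Q$. A rational linear map on $\fa_d$ is determined by its value at a generic vector. Call $\rho$ \emph{generic} if $\lambda(\rho(\gamma))$ is generic for every simple closed curve $\gamma$. For such $\gamma$, the analytic map $\rho\mapsto\lambda(\rho(\gamma))$ is onto the open chamber \cite[Proposition 3.5]{Zhang}. So generic representations are dense, by Baire's theorem. For $d=2$ every representation is generic.

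\subsection{Simple curves and twists}
A \emph{handle pair} is a pair $(a,b)$ in $\Gamma$ represented, after moving the base point, by two simple loops that meet only there, transversally. Then all $a^nb$ are nonseparating simple closed curves, and $(a,b^{-1})$ is again a handle pair. Any two nonseparating simple closed curves are joined by a chain in which consecutive curves meet once \cite[Chapter 4]{FM}.

Given $\rho$ and a handle pair, we choose a basis in which $\rho(a)$ is the diagonal matrix $e^u$, where $u=\lambda(\rho(a))$, and we put $B=\rho(b)$. The group $\Gamma$ is an HNN extension, with stable letter $b$, of a subgroup $\pi_1(S\setminus a)$ containing $a$ and $b^{-1}ab$. For $v\in\fa_d$, let $\rho^v$ agree with $\rho$ on that subgroup and send $b$ to $e^vB$. By continuity $\rho^v$ is a Hitchin representation. In particular, $\lambda(e^vB)$ is analytic on all of $\fa_d$.

\begin{theorem}[\cite{BCL}, Corollary 4.1 and Theorem 1.1]\label{thm:BCL}
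Let $\rho,\sigma\in\Hit_d(S)$.
\begin{enumerate}[(a)]
\item If $\gamma_1,\gamma_2$ have disjoint axes, then any $d$ of the $2d$ eigenlines of $\rho(\gamma_1)$ and $\rho(\gamma_2)$ span $\R^d$.
\item If $g\ge3$ and $\lambda_1(\rho(\gamma))=\lambda_1(\sigma(\gamma))$ for every oriented nonseparating simple closed curve $\gamma$, then $\rho=\sigma$.
\end{enumerate}
\end{theorem}

The columns of $B$ are eigenvectors of $\rho(bab^{-1})$. By (a), all minors of $B$ are nonzero.

\subsection{Mapping class group action}
\begin{theorem}[\cite{Shackleton}, Theorem 1]\label{thm:curves}
Every injective simplicial map between the curve complexes of two closed oriented surfaces of the same genus $g\ge2$ is induced by a homeomorphism.
\end{theorem}

The action of $\MCG(S)$ on $\T(S)$ is faithful for $g\ge3$. For $g=2$ its kernel is generated by the hyperelliptic involution $\iota$. This involution reverses every nonseparating simple closed curve, and it preserves every separating one together with its orientation. Let $\mathcal Z$ be the subgroup of $\MCG(S)\times\Z_2$ generated by the contragredient involution and, if $g=2$, by $\iota$.

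\begin{lemma}\label{lem:fixed}
If $d\ge3$, the fixed set in $\Hit_d(S)$ of each nontrivial element of $\mathcal Z$ is a closed submanifold of codimension at least two.
\end{lemma}

\begin{proof}
Use Hitchin's parametrization \cite{Hitchin} by $\bigoplus_{k=2}^dH^0(X,K_X^k)$. The contragredient involution acts by $(-1)^k$ on the $k$-differentials, and $\iota$ acts by pull-back. On a curve $y^2=p(x)$ of genus two, $\iota$ fixes the cubic differential $dx^3/y^2$ and negates $dx^3/y^3$. So each fixed set is a proper complex subspace.
\end{proof}

\section{Short curves and the asymmetry of the metric}\label{sec:short}

\subsection{A collar lemma}
Since $\varphi$ is positive, there are $c>0$ and $\kappa\ge1$ with $\varphi(v)\le c(v_1-v_d)\le\kappa\varphi(v)$ on the closed chamber. For a geodesic $l\subset\HH$, let $\chi_l$ equal $0$ on one side of $l$, $1$ on the other side, and $1/2$ on $l$. As in \cite{BIPP}, put
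\[
\delta_\rho(p,q)=c\,h(\rho)\int|\chi_l(p)-\chi_l(q)|\,d\nu_\rho(l).
\]
This is a $\Gamma$-invariant pseudometric on $\HH$, and it is additive along hyperbolic geodesics. For $p$ on the axis of $\gamma$, the number $\delta_\rho(p,\gamma p)$ is $c\,h(\rho)$ times the intersection number of $\nu_\rho$ with $\gamma$. By additivity it is also the stable translation length of $\gamma$. Therefore
\begin{equation}\label{eq:delta}
\delta_\rho(p,\gamma p)\ge L_\rho(\gamma)\ \text{ for all }p,\qquad
\delta_\rho(p,\gamma p)\le\kappa L_\rho(\gamma)\ \text{ for $p$ on the axis of $\gamma$}.
\end{equation}
Put $M_\rho(\gamma)=\max\{L_\rho(\gamma),L_\rho(\gamma^{-1})\}$. Then $L_\rho\le M_\rho\le\kappa L_\rho$.

The next lemma is a Margulis lemma derived from entropy, in the spirit of \cite{BM}. Compare the collar lemma of Lee--Zhang \cite{LZ} for unnormalized lengths.

\begin{lemma}\label{lem:collar}
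Let $x,y\in\Gamma$ be noncommuting elements, and suppose $\delta_\rho(p,xp)\le\eta$, where $0<\eta<1$. Then $\delta_\rho(p,yp)\ge\log(1/\eta)-1$.
\end{lemma}

\begin{proof}
The subgroup $H=\langle x,y\rangle$ has infinite index in $\Gamma$, so it is free on $x,y$. Let $R=\delta_\rho(p,yp)$. The words $x^{n_1}y\cdots x^{n_m}y$ with $0\le n_i\le1/\eta$ represent at least $\eta^{-m}/m$ conjugacy classes of $H$. By \eqref{eq:delta}, each has $L_\rho\le m(1+R)$. A conjugacy class of $\Gamma$ contains at most $N$ conjugacy classes of $H$, where $N$ bounds the number of preimages of a point of $X$ in the compact convex core of $H\backslash\HH$. Since $L_\rho$ has entropy one, letting $m\to\infty$ gives $\log(1/\eta)\le1+R$.
\end{proof}

\begin{corollary}\label{cor:disjoint}
There is $\eta_0>0$, independent of $\rho$, such that the primitive closed geodesics with $L_\rho\le\eta_0$ are simple and, up to orientation, pairwise disjoint.
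\end{corollary}

\begin{proof}
Otherwise the axes of two noncommuting elements with $L_\rho\le\eta_0$ cross at a point, which both elements move by at most $\kappa\eta_0$. For small $\eta_0$ this contradicts Lemma \ref{lem:collar}.
\end{proof}

\subsection{Limits of distance functions}

\begin{lemma}\label{lem:segment}
For every $A>0$ there are $R,\eps_0>0$ with the following property. Let $\eps<\eps_0$ and $D(X,\rho)\le A\log(1/\eps)$. Let $\mathsf s\subset\HH$ be a geodesic segment of hyperbolic length $\eps^{-1/2}$ and of $\delta_\rho$-diameter at most $\eta=\eps^{1/3}$. Then $\mathsf s$ lies in the hyperbolic $R$-neighbourhood of the axis of a primitive $a\in\Gamma$ with $|a|\le R$ and $M_\rho(a)\le3\eta$.
\end{lemma}

\begin{proof}
Constants depend only on $A$, $X$ and $\varphi$. The symbols $\dist$ and $\diam$ refer to the hyperbolic metric. Fix finitely many closed geodesics that cut $X$ into discs. Lift each to a compact segment in $\HH$, and let $E$ be the union of these segments. The components of $\HH\setminus\Gamma E$ have bounded diameter. So there is $r$ such that, for each $N$, every geodesic segment of length $Nr$ contains $N$ points of $\Gamma E$ that are pairwise more than $\diam E$ apart.

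By \eqref{eq:delta}, the total $\delta_\rho$-length of the segments forming $E$ is $O(\log(1/\eps))$. By additivity, for every $t>0$ we can cover $E$ by $O(1+t^{-1}\log(1/\eps))$ subsets of $\delta_\rho$-diameter at most $t$. Once $N$ exceeds the number of these subsets, two of the $N$ points lie in distinct translates of the same subset. This gives a constant $C$ such that:
\begin{itemize}
\item[$(\dagger)$] for every $t>0$, every geodesic segment of length at least $C(1+t^{-1}\log(1/\eps))$ contains points $p,q$ with $\delta_\rho(xp,q)\le t$ and $\dist(xp,q)\le\diam E$ for some $x\in\Gamma\setminus\{1\}$.
\end{itemize}

For small $\eps$ we may apply $(\dagger)$ to $\mathsf s$ with $t=\eta$. The resulting $x$ moves every point of $\mathsf s$ by at most $3\eta$ in $\delta_\rho$. Let $a$ generate the centralizer of $x$. Then $M_\rho(a)\le3\eta$ by \eqref{eq:delta}.

Now apply $(\dagger)$ with $t=\frac14\log(1/\eps)$ to any subsegment of $\mathsf s$ of length $5C$. We obtain a point $p$ of that subsegment and $y\ne1$ with
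\[
\delta_\rho(p,yp)\le\tfrac14\log(1/\eps)+\eta,\qquad \dist(p,yp)\le5C+\diam E .
\]
For small $\eps$ the first bound is less than $\log(1/(3\eta))-1$. By Lemma \ref{lem:collar}, $y$ commutes with $x$, so $y$ is a power of $a$. The second inequality now bounds $|a|$. Since $|y|$ is at least the systole of $X$, it also bounds the distance from $p$ to the axis of $a$. The subsegment was arbitrary, so the lemma follows.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $\eps_n\to0$, and let $\rho_n\in\Hit_d(S)$ satisfy
\[
D(\rho_n,X)=O(1/\eps_n),\qquad D(X,\rho_n)=O(\log(1/\eps_n)).
\]
After passing to a subsequence, there are a set $\Delta$ of disjoint simple closed curves, with $M_{\rho_n}(a)\to0$ for $a\in\Delta$, and a compact set $K\subset\mathcal M$ of nonnegative combinations of the oriented curves of $\Delta$, such that
\[
\lim_{n\to\infty}\eps_nD(\rho_n,\sigma)=\max_{\mu\in K}L_\sigma(\mu)\qquad\text{for every }\sigma\in\Hit_d(S).
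\]
\end{proposition}

\begin{proof}
Take $R$ from Lemma \ref{lem:segment}. Along a subsequence, the finite set $\Delta$ of primitive closed geodesics with $|a|\le R$ and $M_{\rho_n}(a)\le3\eps_n^{1/3}$ does not depend on $n$. Its elements are simple and disjoint by Corollary \ref{cor:disjoint}.

Let $K_n\subset\mathcal M$ be the closure of the set of measures $\eps_n\gamma/L_{\rho_n}(\gamma)$, $\gamma\ne1$. Then $\eps_nD(\rho_n,\sigma)=\max_{K_n}L_\sigma$. Taking $\sigma=X$ shows that the masses are uniformly bounded. So a subsequence of $K_n$ has a Hausdorff limit $K$, and the limit formula holds.

Let $\mu\in K$ be nonzero, and write $\mu=\lim\eps_n\gamma_n/L_{\rho_n}(\gamma_n)$. The masses are bounded below, so $L_{\rho_n}(\gamma_n)=O(\eps_n|\gamma_n|)$. For a point $p$ on the axis of $\gamma_n$, let $\mathsf s_p$ be the segment of that axis of length $\eps_n^{-1/2}$ centred at $p$. By additivity and \eqref{eq:delta}, the mean $\delta_{\rho_n}$-diameter of $\mathsf s_p$ over a period is at most
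\[
\eps_n^{-1/2}\,\kappa L_{\rho_n}(\gamma_n)/|\gamma_n|=O(\eps_n^{1/2}).
\]
Hence Lemma \ref{lem:segment} applies to $\mathsf s_p$ for all $p$ outside a set of proportion $O(\eps_n^{1/6})$. For these $p$, the segment $\mathsf s_p$ stays within distance $R$ of a lift of a curve of $\Delta$. Its length tends to infinity, so its tangent vector at $p$ is within $o(1)$ of a unit vector tangent to that lift. Thus $\mu$ is supported on the finitely many closed orbits over $\Delta$.
\end{proof}

\begin{lemma}\label{lem:pinch}
Let $\Delta$ be a nonempty set of disjoint simple closed curves. For small $\eps$ there are $X_\eps\in\T(S)$ on which the curves of $\Delta$ have length $\eps$, all other primitive closed geodesics have length bounded below, and
\[
D(X,X_\eps)=O(\log(1/\eps)),\qquad D(X_\eps,X)\le\eps^{-1}\max_{a\in\Delta}|a|+O(1).
\]
If $\Delta=\{a\}$, there is a sequence $\eps_n\to0$ with $\eps_nD(X_{\eps_n},\rho)\to M_\rho(a)$ for all $\rho\in\Hit_d(S)$.
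\end{lemma}

\begin{proof}
Extend $\Delta$ to a pants decomposition. Give the curves of $\Delta$ length $\eps$, and keep the other lengths and all twist angles of $X$. For $a\in\Delta$, let $N_a\supset N_a^0$ be the collars of $a$ in $X_\eps$ whose boundary curves have lengths $1$ and $1/10$. Their widths are $O(\log(1/\eps))$. The geometry of the complement of the $N_a^0$ converges as $\eps\to0$, which gives the lower bound on the other lengths.

Since the twist angles are fixed, there are homeomorphisms $\phi_\eps:X_\eps\to X$, compatible with the markings, with two properties. They are uniformly bi-Lipschitz outside the $N_a^0$. They map each $N_a$ onto a fixed annulus about $a$, preserving the angular coordinate and rescaling the radial one, linearly on $N_a^0$. Then $\phi_\eps^{-1}$ is $O(\log(1/\eps))$-Lipschitz, which gives the first estimate.

For the second, take a closed geodesic of $X_\eps$ not contained in $\Delta$, and cut it along the boundaries of the $N_a$. An arc of length $l$ that misses the $N_a^0$ has image of length $O(l)$. Any other arc lies in some $N_a$, has length $l\ge1$, and turns at most $l/\eps$ times around $a$. Its image is homotopic, with fixed endpoints, to a path of length at most $l|a|/\eps+O(1)$. Summing over the arcs gives the second estimate.

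If $\Delta=\{a\}$, apply Proposition \ref{prop:limit}. Every element of $K$ has the form $t_+a+t_-a^{-1}$. Taking $\sigma=X$ and using the second estimate gives $t_++t_-\le1$. So the limit is at most $M_\rho(a)$. The opposite inequality holds by the definition of $D$.
\end{proof}

We refer to the family $X_\eps$ as \emph{pinching} $\Delta$.

\subsection{The induced homeomorphism}

\begin{proposition}\label{prop:homeo}
Let $g'\le g$, let $\varphi,\varphi'$ be positive, and let $\T(S)\subset U\subset\Hit_d(S)$. Suppose that $F:U\to\Hit_{d'}(S')$ preserves distances. Then there are a homeomorphism $f:S\to S'$ and constants $c(a)\ge0$, one for each oriented simple closed curve $a$, such that
\begin{equation}\label{eq:max}
\max_{e=\pm1}L_\rho(a^e)=\max_{e=\pm1}c(a^e)\,L'_{F(\rho)}(f(a)^e)\qquad\text{for all }\rho\in U.
\end{equation}
\end{proposition}

\begin{proof}
Fix $a$. Take $X_{\eps_n}$ from the last assertion of Lemma \ref{lem:pinch}, and put $\sigma_n=F(X_{\eps_n})$. By the triangle inequality, $\sigma_n$ satisfies the hypotheses of Proposition \ref{prop:limit} in $\Hit_{d'}(S')$. Pass to a subsequence, let $\Delta$ and $K$ be the resulting objects on $S'$, and put $G(\sigma)=\max_KL'_\sigma$. Then $G(F(\rho))=M_\rho(a)$ for $\rho\in U$. In particular, $\Delta\neq\emptyset$ and $G(\sigma_n)=\eps_n$. With $\beta$ running over the oriented curves of $\Delta$, linearity gives
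\[
G(\sigma)\le G(\sigma_n)\max_\beta\frac{L'_\sigma(\beta)}{L'_{\sigma_n}(\beta)}\le\eps_nD'(\sigma_n,\sigma)\longrightarrow G(\sigma).
\]
So along a subsequence each $\eps_n/L'_{\sigma_n}(\beta)$ converges to some $c_\beta\ge0$, and
\begin{equation}\label{eq:maxbeta}
M_\rho(a)=\max_\beta c_\beta L'_{F(\rho)}(\beta)\qquad\text{for all }\rho\in U .
\end{equation}
Let $\Phi(a)$ be the nonempty set of curves of $\Delta$ for which some orientation has $c_\beta>0$. The ratio of $M_\rho(a)$ to $\max_{\beta\in\Phi(a)}M'_{F(\rho)}(\beta)$ lies between two positive constants independent of $\rho$.

Let $a_1,\dots,a_{3g-3}$ be a pants decomposition. Pinching all of its curves makes every curve of $\bigcup_i\Phi(a_i)$ short for $F(X_\eps)$. By Corollary \ref{cor:disjoint} these curves are disjoint, so there are at most $3g'-3$ of them. Pinching all the curves except $a_i$ shows that $\Phi(a_i)$ contains a curve lying in no other $\Phi(a_j)$. Hence $g'=g$, and each $\Phi(a_i)$ is a single curve.

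Thus $\Phi$ is a simplicial map of curve complexes. It is injective, because pinching $a$ keeps every other simple curve from becoming short. By Theorem \ref{thm:curves} it is induced by a homeomorphism $f$, and \eqref{eq:maxbeta} becomes \eqref{eq:max}.
\end{proof}

\section{Eigenvalues along Dehn twists}\label{sec:twist}

\subsection{Expansions}
Let $\DD$ be the ring of real series $\sum_sc_se^{-st}$ whose exponents $s$ form a locally finite subset of $[0,\infty)$ and which converge absolutely for large $t$. Looking at the smallest exponent gives two facts. The ring $\DD$ is an integral domain, and an element of $\DD[t]$ that vanishes at infinitely many positive integers is zero.

For a nonzero functional $\psi=\sum m_j\omega_j$, let $J(\psi)=\{j:m_j\ne0\}$. Let $\RR(\psi)$ be the set of positive roots $\alpha_p+\dots+\alpha_q$ for which exactly one of $p,\dots,q$ lies in $J(\psi)$. It contains $\alpha_j$ for $j\in J(\psi)$. Every other simple root is a difference of two of its elements, so $\RR(\psi)$ spans $\fa_d^*$.

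\begin{lemma}\label{lem:expansion}
Let $\rho\in\Hit_d(S)$, and let $(a,b)$ be a handle pair with $\rho(a)=e^u$ and $\rho(b)=B$. For large $t$ there is an absolutely convergent expansion
\[
\psi(\lambda(e^{tu}B))=t\psi(u)+c_0+\sum_\beta c_\beta e^{-t\beta(u)},
\]
where $\beta$ runs over the nonempty sums of elements of $\RR(\psi)$. If $\beta\in\RR(\psi)$ contains $\alpha_j$ with $j\in J(\psi)$, then $c_\beta$ is a positive multiple of $m_j$.
\end{lemma}

\begin{proof}
Fix $j$, and put $O=\{1,\dots,j\}$. For $j$-element subsets $I,I'$ of $\{1,\dots,d\}$, let $B_{II'}$ be the corresponding minor. Put $u_I=\sum_{i\in I}u_i$ and $z_I=e^{-t(u_O-u_I)}$. Passing to the $j$th exterior power shows that $\omega_j(\lambda(e^{tu}B))-t\omega_j(u)$ is the logarithm of the spectral radius of the matrix $(z_IB_{II'})$.

Regard the $z_I$ with $I\ne O$ as independent variables. When they vanish, the matrix has a single nonzero row, and $B_{OO}\neq0$ is a simple eigenvalue. Near that point, the logarithm of the spectral radius is therefore a convergent power series
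\[
\log|B_{OO}|+\sum_{I\ne O}\frac{B_{OI}B_{IO}}{B_{OO}^2}\,z_I+(\text{terms of higher degree}).
\]

The product $B_{OI}B_{IO}$ does not depend on the scaling of the eigenbasis. It is a continuous and nowhere vanishing function on the connected space $\Hit_d(S)$. For $d=2$, the fixed points of $B$ lie on opposite sides of the axis $(0,\infty)$ of $a$, so after a change of signs all entries of $B$ are positive. Symmetric powers of such a matrix have nonnegative minors. Hence $B_{OI}B_{IO}>0$ on the Fuchsian locus, and thus everywhere.

The functional $u\mapsto u_O-u_I$ is a sum of $|I\setminus O|$ positive roots containing $\alpha_j$, and each single such root arises from exactly one $I$. So the series for $\omega_j$ involves only sums of positive roots containing $\alpha_j$. A single such root comes only from a linear term, and it has a positive coefficient.

Now sum over $j\in J(\psi)$. A positive root containing $\alpha_j$ is a sum of elements of $\RR(\psi)$. An element of $\RR(\psi)$ occurs in the series of exactly one $\omega_j$ with $j\in J(\psi)$. The lemma follows.
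\end{proof}

\begin{lemma}\label{lem:relation}
In Proposition \ref{prop:homeo}, suppose that $U$ is open, $S'=S$ and $f$ is the identity. Let $\rho\in U$ and $\sigma=F(\rho)$. For each handle pair $(a,b)$, there are a positive multiple $\psi$ of $\varphi$ or $\varphi^*$, and $\psi'\in\{\varphi',\varphi'^*\}$, such that
\begin{equation}\label{eq:relation}
\psi'(\lambda(\sigma(a^nb)))=\psi(\lambda(\rho(a^nb)))\qquad\text{for all }n\in\Z .
\end{equation}
\end{lemma}

\begin{proof}
Put $\gamma_n=a^nb$. For small $s$, put $\rho_s=\rho^{su}\in U$ and $\sigma_s=F(\rho_s)$, so that $\rho_s(\gamma_n)=e^{(n+s)u}B$. Call $s$ \emph{good} if, for some signs $e,e'$, the ratio $L'_{\sigma_s}(\gamma_n^{e'})/L_{\rho_s}(\gamma_n^e)$ is independent of $n\in\Z$. We must show that $0$ is good. The set of good $s$ is closed. So it suffices to find a good one among any five distinct small values.

By \eqref{eq:max}, for each $s$ and $n$ there are signs with $L_{\rho_s}(\gamma_n^e)=c(\gamma_n^{e'})L'_{\sigma_s}(\gamma_n^{e'})$. There are only four pairs of signs. Hence two of the five values, say $s_1$ and $s_2$, share one pair $(e,e')$ for infinitely many $n>0$. By Lemma \ref{lem:expansion}, for large $n$ we have
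\[
L_{\rho_{s_i}}(\gamma_n^e)=A_i\,(n+E_i(n)),\qquad L'_{\sigma_{s_i}}(\gamma_n^{e'})=A_i'\,(n+E_i'(n)),
\]
with $A_i,A_i'>0$ and $E_i,E_i'\in\DD$. Eliminating $c(\gamma_n^{e'})$ and comparing leading coefficients gives
\[
(t+E_1)(t+E_2')=(t+E_2)(t+E_1')\quad\text{in }\DD[t].
\]
Evaluating these polynomials at $-E_1\in\DD$ gives $(E_2-E_1)(E_1'-E_1)=0$. The constant term of $E_2-E_1$ is $s_2-s_1\ne0$, so $E_1'=E_1$. Both lengths for $s_1$ extend to analytic functions of $n\in\R$, and we have shown that these are proportional for large real $n$. Hence $s_1$ is good.
\end{proof}

\subsection{Recovering the eigenvalues}

\begin{proposition}\label{prop:jordan}
Assume that $d'\le d$ or that $\varphi'$ is dominant. Let $\rho\in\Hit_d(S)$ be generic, and let $\sigma\in\Hit_{d'}(S)$ satisfy the conclusion of Lemma \ref{lem:relation} for every handle pair.
\begin{enumerate}[(a)]
\item If $d=2$, then $\sigma$ and the Fuchsian point $\rho\in\Hit_{d'}(S)$ have the same eigenvalues on every nonseparating simple closed curve.
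\item If $d\ge3$, then $d'=d$, and $\varphi'$ is a positive multiple of $\varphi$ or $\varphi^*$. One of $\rho,\rho^*$ has the same eigenvalues as $\sigma$ on every nonseparating simple closed curve.
\end{enumerate}
\end{proposition}

\begin{proof}
For a handle pair $(a,b)$, let $u,B$ and $u',B'$ be the data of $\rho$ and of $\sigma$. By \eqref{eq:relation},
\begin{equation}\label{eq:series}
\psi'(\lambda(e^{tu'}B'))=\psi(\lambda(e^{tu}B))\quad\text{in }\DD[t].
\end{equation}
Let $\mathcal N$ be the additive semigroup generated by the numbers $\alpha_i(u)$. It contains all positive exponents on the right.

\smallskip
\textbf{Step 1: $\beta(u')\in\mathcal N$ for every $\beta\in\RR(\psi')$.}
Suppose first that $d'\le d$. Since $u$ is generic, no terms cancel on the right of \eqref{eq:series}. The exponents there span a $\Q$-vector space of dimension $d-1$. Those on the left lie in the span of the $d'-1$ numbers $\alpha'_k(u')$. So $d'=d$ and $u'$ is generic. No terms cancel on the left either, and the claim follows.

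Suppose now that $\varphi'$, and hence $\psi'$, is dominant. If the claim fails, let $s$ be the least number $\beta(u')\notin\mathcal N$ with $\beta\in\RR(\psi')$. By minimality, no sum of two or more elements of $\RR(\psi')$ has the value $s$ at $u'$. By Lemma \ref{lem:expansion}, the coefficient of $e^{-st}$ on the left is then positive. This contradicts $s\notin\mathcal N$.

\smallskip
\textbf{Step 2: one linear map matches the eigenvalues.}
Write $\beta(u')=\sum n_i\alpha_i(u)$ with integers $n_i\ge0$. By Theorem \ref{thm:facts}(a), the $n_i$ are bounded independently of the handle pair. As $\RR(\psi')$ spans $\fa_{d'}^*$, we get $u'=\theta_a(u)$ for a rational linear map $\theta_a:\fa_d\to\fa_{d'}$ in a finite set independent of $a$. Since $u$ is generic, $\theta_a$ is unique. It is thus defined for every oriented nonseparating simple closed curve $a$.

For a handle pair, $\theta_{a^nb}$ takes one value $\theta$ for infinitely many $n>0$. Therefore
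\begin{equation}\label{eq:theta}
\lambda(e^{tu'}B')=\theta(\lambda(e^{tu}B))
\end{equation}
holds in $\DD[t]$, coordinate by coordinate. By analyticity it holds for all real $t$. The linear term gives $\theta=\theta_a$, and $t=0$ gives $\theta=\theta_b$. Following chains of handle pairs, we see that $\theta_a=\theta$ for all $a$.

\smallskip
\textbf{Step 3: identifying $\theta$.}
For $1\le k<d'$, put $\xi_k=\omega_k'\circ\theta$. Then $\xi_k(u)>0$. Apply $\omega_k'$ to \eqref{eq:theta}. By Lemma \ref{lem:expansion}, the least positive exponent on the left is $\alpha_k'(u')$. On the right it is $\alpha_{j(k)}(u)$ for some $j(k)\in J(\xi_k)$. Since $u$ is generic,
\[
\alpha_k'\circ\theta=\alpha_{j(k)}\qquad(1\le k<d').
\]
If $d=2$, all the $\alpha_k'(u')$ equal the hyperbolic length $\alpha_1(u)$. This proves (a).

Let $d\ge3$. Every positive exponent on the left is now the value at $u$ of a sum of simple roots that includes $\alpha_{j(k)}$. On the right, $\alpha_j(u)$ occurs for each $j\in J(\xi_k)$. Hence $J(\xi_k)=\{j(k)\}$, so $\xi_k$ is a multiple of $\omega_{j(k)}$. Put $\omega_0=\omega_d=0$ and $\xi_0=\xi_{d'}=0$. The identity $\alpha_k'=2\omega_k'-\omega_{k-1}'-\omega_{k+1}'$ gives
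\begin{equation}\label{eq:cartan}
\xi_{k+1}=2\xi_k-\xi_{k-1}-\alpha_{j(k)} .
\end{equation}
With $j=j(1)$, this reads $\xi_2=2(\xi_1-\omega_j)+\omega_{j-1}+\omega_{j+1}$. The left side involves at most one fundamental weight. As $d\ge3$, we conclude that $\xi_1=\omega_j$ and $j\in\{1,d-1\}$.

Replacing $\rho$ by $\rho^*$ if necessary, assume $j=1$. Suppose that $k<d$ and that $\xi_i=\omega_i$ for all $i\le k$. Then $\xi_k\ne0$, so $k<d'$ and $j(k)=k$, and \eqref{eq:cartan} gives $\xi_{k+1}=\omega_{k+1}$. By induction $\xi_d=0$. Hence $d'=d$ and $\theta$ is the identity.

Finally, \eqref{eq:series} and \eqref{eq:theta} show that $\psi'\circ\theta-\psi$ vanishes on $\lambda(e^{tu}B)$ for large $t$. By Lemma \ref{lem:expansion} and the genericity of $u$, this functional is zero. So $\varphi'$ is a positive multiple of $\varphi$ or $\varphi^*$.
\end{proof}

\subsection{Exceptional surface: genus two}
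In genus two, $\rho$ and $\iota_*\rho^*$ have the same eigenvalues on all nonseparating simple closed curves. We need the following replacement for Theorem \ref{thm:BCL}(b).

\begin{proposition}\label{prop:genus2}
Let $g=2$, and let $\rho,\sigma\in\Hit_d(S)$ have the same eigenvalues on every oriented nonseparating simple closed curve. If $d\ge3$ and $\rho$ is generic, then $\sigma\in\{\rho,\iota_*\rho^*\}$. If $\rho$ is Fuchsian, then $\sigma=\rho$.
\end{proposition}

\begin{proof}
In this proof primes refer to $\sigma$, and $\propto$ means equality up to a nonzero constant. Let $c$ be a simple closed curve cutting $S$ into one-holed tori $S_1,S_2$, so that $\Gamma=\Gamma_1*_{\langle c\rangle}\Gamma_2$. Choose nonseparating curves $a_i\subset S_i$, and a simple closed curve $\zeta$ that crosses $c$ twice and each $a_i$ once. Take the base point in $c\cap\zeta$. Closing up the two arcs of $\zeta$ by one arc of $c$, write $\zeta=b_1b_2$ with $b_i\in\Gamma_i$. Join $a_i$ to the base point along the initial part of $b_i$. Then $(a_i,b_i)$ is a handle pair generating $\Gamma_i$, and the pair-of-pants group $\langle a_i,c\rangle$ contains $b_i^{-1}a_ib_i$.

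Twisting $\zeta$ along $a_1$, $c$ and $a_2$ gives the nonseparating simple curves
\[
a_1^nb_1c^ka_2^mb_2c^{-k},\qquad n,k,m\in\Z .
\]
Their traces for $\rho$ and for $\sigma$ are exponential polynomials in $(n,k,m)$ with real exponents and equal squares. So they agree up to one overall sign.

Write $\rho(c)=e^z$ with $z=\lambda(\rho(c))$, and put $B_i=\rho(b_i)$. Let $x_1,\dots,x_d$ be an ordered eigenbasis of $\rho(a_1)$, with dual basis $x^1,\dots,x^d$. Let $y_1$ and $y^1$ be the top eigenvector of $\rho(a_2)$ and the dual covector. The eigenvalues of $a_1$ and $a_2$ agree for $\rho$ and $\sigma$. Comparing coefficients in $n$ and $m$ therefore gives
\begin{equation}\label{eq:PQ}
P_p'Q_p'=\pm P_pQ_p,\quad\text{where}\quad P_p(k)=y^1(B_2e^{-kz}x_p),\quad Q_p(k)=x^p(B_1e^{kz}y_1),
\end{equation}
for $1\le p\le d$ and all $k\in\mathbb C$. The function $P_p$ is a combination of the $e^{-kz_i}$, and $Q_p$ is a combination of the $e^{kz_i}$. All the coefficients are nonzero by Theorem \ref{thm:BCL}(a), because the axes of conjugates of $a_1$ and $a_2$ miss the axis of $c$. It follows that $P_1,\dots,P_d$ are linearly independent, and so are $Q_1,\dots,Q_d$. The same holds for $\sigma$. We claim that
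\begin{equation}\label{eq:claim}
z'=z\quad\text{and}\quad P_p'\propto P_p\ \text{ for all }p,
\end{equation}
after possibly replacing $\sigma$ by $\iota_*\sigma^*$ in the generic case.

\smallskip
\textbf{Case 1: $d\ge3$ and $\rho$ is generic.}
The $d(d-1)$ numbers $z_j-z_i$ with $i\ne j$ are distinct, and all occur as exponents in \eqref{eq:PQ}. So the positive roots take the same set of values at $z$ and at $z'$, and $z'$ is generic. In this set, the values of simple roots are those that are not sums of two elements. Two simple roots are adjacent exactly when the sum of their values lies in the set. Hence $z'$ is $z$ or $(-z_d,\dots,-z_1)$. Replacing $\sigma$ by $\iota_*\sigma^*$ preserves the hypothesis and exchanges these two possibilities, so we may assume $z'=z$.

Let $r_i$ and $r_j'$ be the ratios of corresponding coefficients of $P_p',P_p$ and of $Q_p',Q_p$. By \eqref{eq:PQ}, the product $r_ir_j'$ is the same for all $i\ne j$. Since $d\ge3$, the ratio $r_i$ is independent of $i$. This is \eqref{eq:claim}.

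\smallskip
\textbf{Case 2: $\rho$ is Fuchsian.}
Let $P_+,P_-$ and $Q_+,Q_-$ be the functions $P_1,P_2$ and $Q_1,Q_2$ of the underlying representation in $\PSL_2(\R)$. Taking symmetric powers gives
\[
P_p\propto P_+^{d-p}P_-^{p-1},\qquad Q_p\propto Q_+^{d-p}Q_-^{p-1}.
\]
Let $l$ be the hyperbolic length of $c$. Each of $P_\pm,Q_\pm$ is a combination of $e^{kl/2}$ and $e^{-kl/2}$, determined up to a constant by its complex zeros, which are simple. Write $a_i^\pm$ for the attracting and repelling fixed points of $a_i$, and let $c^k$ act on the Riemann sphere for $k\in\mathbb C$. Then
\[
P_\pm(k)=0\iff c^{-k}a_1^\pm=b_2^{-1}a_2^-,\qquad Q_\pm(k)=0\iff c^{-k}b_1^{-1}a_1^\mp=a_2^+ .
\]
In particular, $P_+$ and $P_-$ have no common zero.

The isometry $\iota$ rotates the geodesic $c$ by a half turn and reverses the geodesics $\zeta,a_1,a_2$. It has a lift that translates the axis of $c$ along the chosen arc, from one crossing with $\zeta$ to the other. This lift conjugates $a_1$ to $b_1^{-1}a_1^{-1}b_1$, conjugates $b_2^{-1}a_2b_2$ to $a_2^{-1}$, and commutes with $c^k$. So it carries the first equation to the second. Thus $Q_\pm\propto P_\pm$, and \eqref{eq:PQ} becomes
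\begin{equation}\label{eq:square}
P_p'Q_p'\propto P_+^{2(d-p)}P_-^{2(p-1)} .
\end{equation}

By the Vandermonde determinant, a nonzero sum of $d$ exponentials has zeros of order at most $d-1$. Taking $p=1$, we see that $P_1'$ and $P_+^{d-1}$ have the same zeros with the same multiplicities. By Hadamard's factorization theorem, their quotient is the exponential of an affine function. The coordinates of $z$ and of $z'$ sum to zero, so $z'=z$.

Up to the factor $e^{-(d-1)kl/2}$, all the $P_p'$ and $Q_p'$ are now polynomials of degree $d-1$ in $e^{kl}$. By \eqref{eq:square}, we have $P_p'\propto P_{\pi(p)}$ and $Q_p'\propto P_{\pi'(p)}$, where $\pi(p)+\pi'(p)=2p$. Linear independence shows that $\pi$ and $\pi'$ are permutations. By induction on $p$, both are the identity. This proves \eqref{eq:claim}.

\smallskip
We finish both cases together. By \eqref{eq:claim}, the coordinates of $x_p'$ and $x_p$ in the eigenbases of $c$ differ only by a scalar depending on $p$ and by one diagonal matrix. So, after a conjugation, $\sigma=\rho$ on $\langle a_1,c\rangle$. This group contains $b_1^{-1}a_1b_1$, so $B_1'=ZB_1$ with $Z$ diagonal in the basis $(x_p)$. In that basis the diagonal entries of $B_1$ are nonzero. Hence the identity $\tr(\rho(a_1)^nZB_1)=\pm\tr(\rho(a_1)^nB_1)$ forces $Z=\pm I$. Thus $\sigma=\rho$ on $\Gamma_1$.

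Exchanging the roles of the two tori shows that $\sigma=W\rho W^{-1}$ on $\Gamma_2$, for some $W$ commuting with $e^z$. Then $P_1'(k)\propto y^1(B_2W^{-1}e^{-kz}x_1)$. By \eqref{eq:claim}, $W$ is scalar. Therefore $\sigma=\rho$.
\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:homeo}, we may compose $F$ with the map induced by a homeomorphism and assume that $S'=S$ and that \eqref{eq:max} holds with $f$ the identity. Lemma \ref{lem:relation} and Proposition \ref{prop:jordan} then apply to $\rho$ and $F(\rho)$ for every generic $\rho\in U$.

\smallskip
\textbf{Case 1: $d=2$.}
Every $\rho$ is generic. By Proposition \ref{prop:jordan}(a), $F(\rho)$ has the eigenvalues of the Fuchsian point $\rho$ on all nonseparating simple closed curves. So it equals that point, by Theorem \ref{thm:BCL}(b) if $g\ge3$ and by Proposition \ref{prop:genus2} if $g=2$.

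\smallskip
\textbf{Case 2: $d\ge3$.}
By Proposition \ref{prop:jordan}(b), $d'=d$ and $\varphi'$ is a positive multiple of $\varphi$ or $\varphi^*$. The two metrics therefore coincide, and we may take $\varphi'=\varphi$. By Theorem \ref{thm:BCL}(b) and Proposition \ref{prop:genus2}, $F(\rho)$ lies in the $\mathcal Z$-orbit of $\rho$ for every generic $\rho\in U$. The finitely many sets
\[
Y_\tau=\{\rho\in U:L_{F(\rho)}=L_{\tau\rho}\},\qquad\tau\in\mathcal Z,
\]
are closed in $U$. They cover a dense subset, so they cover $U$.

Let $U_0\subset U$ be the set of points with trivial stabilizer in $\mathcal Z$. By Lemma \ref{lem:fixed}, it is connected and dense. Suppose that $Y_\tau$ and $Y_{\tau'}$ meet in $U_0$. By Theorem \ref{thm:CDPW}, either $\tau=\tau'$, or $\varphi=\varphi^*$ and $\tau,\tau'$ differ by the contragredient involution. In both cases $Y_\tau=Y_{\tau'}$. By connectedness, a single $Y_\tau$ contains $U_0$, and hence equals $U$. So $F=\tau$ as a map to $\Hit_d^\varphi(S)$. Absorbing $\iota$ into the homeomorphism if necessary, we obtain (b).
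\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Apply Theorem \ref{thm:main} with $U=\Hit_d(S)$. Every distance-preserving self-map of $\Hit_d^\varphi(S)$ is then induced by an element of $\MCG(S)\times\Z_2$. An element acting trivially fixes the Fuchsian locus pointwise, so it belongs to $\mathcal Z$. By Lemma \ref{lem:fixed}, $\mathcal Z$ has a free orbit in $\Hit_d(S)$. Hence the kernel of the action is trivial if $\varphi\ne\varphi^*$, and it is the factor $\Z_2$ if $\varphi=\varphi^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The conditions are clearly sufficient. Conversely, given an isometry, apply Proposition \ref{prop:homeo} to it or to its inverse. This gives $g=g'$. Passing to the inverse again if necessary, we may assume $d'\le d$. If $d=2$, then $d'=2$ and all positive functionals are proportional. If $d\ge3$, apply Theorem \ref{thm:main}(b).
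\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
The two assertions follow from parts (a) and (b) of Theorem \ref{thm:main}, with $S'=S$ and $U=\Hit_d(S)$.
\end{proof}

\end{document}
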